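\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}

\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bH}{\mathbb{H}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bX}{\mathbb{X}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\Gm}{\mathbb{G}_{\rm m}}
\newcommand{\git}{/\!\!/}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\spec}{\operatorname{Spec}}
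\newcommand{\wt}{\operatorname{wt}}

\newtheorem{Teo}{Theorem}[section]
\newtheorem{Lemma}[Teo]{Lemma}
\newtheorem{Prop}[Teo]{Proposition}
\newtheorem{Cor}[Teo]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[Teo]{Definition}
\newtheorem{Notation}[Teo]{Notation}
\newtheorem{Oss}[Teo]{Remark}
\newtheorem{EG}[Teo]{Example}

\begin{document}
\title[Maps from stable varieties to Artin stacks]{Projective moduli of maps from stable varieties to Artin stacks}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We construct projective good moduli spaces which compactify the polystable maps from stable varieties of any dimension to a quotient stack with projective good moduli space. The target may have infinite stabilizers, and every boundary point carries an everywhere defined map from a semi log canonical Deligne--Mumford stack. In particular, over bases of any dimension, we compactify moduli of stable principal bundles by principal bundles, and moduli of generically K-stable Fano fibrations by K-semistable Fano fibrations.
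\end{abstract}
\maketitle

\section{Introduction}
Many objects living on a projective variety $Z$ are maps from $Z$ to an algebraic stack. A principal bundle is a map to a classifying stack, and a family of K-semistable Fano varieties is a map to the K-moduli stack. Does a one-parameter family of such objects have a limit of the same kind? Can the limits be organized in a projective moduli space? For a projective target the answers are given by the stable maps of Kontsevich \cite{Kon}, extended to surfaces by Alexeev \cite{Ale} and to all dimensions by Dervan and Ross \cite{DR}. For maps from curves to a Deligne--Mumford stack they are given by the twisted stable maps of Abramovich and Vistoli \cite{AV}; see \cite{AH,Jia} for stacky domains of higher dimension.

Targets with infinite stabilizers are harder, already for curves. Besides the classical cases of line bundles and vector bundles \cite{Cap,Pan,SchH}, there are degenerations of principal bundles \cite{Sol,Bal,MS}, quasimaps \cite{CKM}, and gauged maps from a fixed curve \cite{HLH}. For a quotient stack $\cM$ with projective good moduli space, Di Lorenzo and Inchiostro \cite{DLI} proved that maps from twisted curves to $\cM$ have limits, as a first step towards a compact moduli space. They later built one for curves whose generic point goes to the properly stable locus \cite{DLI2}. The general problem for curves is discussed in \cite[Problem 6.4]{AHL} and in \cite{HHIS}, where a solution for $\cB\SL_N$ is announced.

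In higher dimension most known compactifications give up the map: the boundary of the moduli space of principal bundles is filled with singular sheaves \cite{Sch,Lan}. Vector bundles are kept on the boundary by the bubble trees of \cite{MTT}, in rank two on a surface, and by the constructions of \cite{Tim}, which allow non-reduced domains.

In this paper we treat all dimensions and all the targets of \cite{DLI} at once. In Section \ref{sec:def} we define a Gieseker-type stability condition for maps to $\cM$, and a class of boundary objects which we call \emph{decorated twisted maps}. Here is an informal version of the main theorem.

\begin{Teo}[Theorem \ref{thm:main}]\label{thm:intro}
Let $\cM$ be a quotient stack with projective good moduli space $M$, and let $d\ge1$. Consider the maps $\phi\colon Z\to\cM$ with fixed numerical invariants such that $Z\to M$ is a stable map of dimension $d$. There is an algebraic stack $\cT^{\rm ss}$ of finite type, parametrizing semistable decorated twisted maps, such that:
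\begin{enumerate}
\item $\cT^{\rm ss}$ has a projective good moduli space;
\item each object of $\cT^{\rm ss}$ includes a flat proper family $\cX$ of semi log canonical Deligne--Mumford stacks and a representable morphism $\cX\to\cM$;
\item a saturated open substack of $\cT^{\rm ss}$ parametrizes maps $\phi$ as above, with no further data, and its closed points are all the polystable ones.
\end{enumerate}
\end{Teo}

A map sending the generic points of $Z$ to the properly stable locus is always polystable, but this locus may be empty. The theorem also holds for a fixed domain $Z$. We single out two consequences.

\begin{Cor}[Section \ref{sub:bundles}]\label{cor:bundles}
Let $Z$ be a smooth polarized projective variety and $G_0$ a connected reductive group. The stack of slope stable $G_0$-bundles on $Z$ with fixed numerical invariants is a dense saturated open substack of a stack with projective good moduli space. This stack carries a family of $G_0$-bundles on semi log canonical Deligne--Mumford stacks $\cX\to Z$, and each of them is isomorphic to $Z$ over the complement of a subset of codimension at least two.
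\end{Cor}

\begin{Cor}[Section \ref{sub:fano}]\label{cor:fano}
Consider families of K-semistable Fano varieties with K-stable generic fibers and fixed numerical invariants, over varying stable varieties of dimension $d$. Their moduli stack is a saturated open substack of a stack with projective good moduli space, over which the universal object extends to a family of K-semistable Fano varieties over semi log canonical Deligne--Mumford bases.
\end{Cor}

The method also shows that every one-parameter family of maps from semi log canonical varieties to $\cM$, semistable or not, has a limit with semi log canonical domain (Theorem \ref{thm:extension}). This is a version of the main theorem of \cite{DLI} in any dimension.

The proof has two stages. First we keep the stable map $Z\to M$ and let its lift to $\cM$ become singular. What remains of the lift is a torsion free sheaf $\cE$ with a system of invariant tensors, and we construct the moduli space of these by GIT. Then we attach to each such sheaf a proper \emph{Deligne--Mumford} stack $\cW\to Z$ with a morphism $\cW\to\cM$, compatibly with base change. The singularities of the lift are resolved by taking stable maps to $\cW$.

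Several ideas come from earlier work. The decorations extend Schmitt's singular principal bundles \cite{Sch}, and the GIT argument follows Simpson \cite{Sim} and G\'omez--Sols \cite{GS}. For classifying stacks, the first stage was carried out for families of integral varieties in \cite{Lan} and for nodal curves in \cite{MS}. The stack $\cW$ uses complete collineations \cite{Vai,Kau} in the manner of non-abelian symplectic cutting \cite{MT}. Passing to a proper Deligne--Mumford stack over $\cM$ is the strategy of \cite{DLI2}, and adding data which is invisible on the interior is advocated in \cite{HHIS}.

\subsection*{What is left open}
The stack $\cT^{\rm ss}$ depends on a presentation of $\cM$ and on numerical parameters, and on the boundary the decoration is part of the data. So $\cT^{\rm ss}$ is not an open substack of the stack of all maps, which is what \cite[Problem 6.4]{AHL} asks for; for $d=1$ its domains are not required to be quasi stable as in \cite{DLI}. A strictly semistable map whose polystable degeneration is singular appears in the first stage, but we do not claim that it survives in the second. We do not treat markings or virtual classes.

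\subsection*{Organization of the paper}
Section \ref{sec:def} contains the definitions and the construction of $\cW$. In Section \ref{sec:sheaves} we build the moduli space of decorated sheaves (Theorem \ref{thm:sheaves}). In Section \ref{sec:twisted} we prove what we need about stable maps to $\cW$. The two are combined in Section \ref{sec:proof}, and the corollaries are deduced in Section \ref{sec:examples}.

\subsection*{Conventions}
We work over $\bC$, with stacks locally of finite type. We use freely that invariants of reductive groups, GIT semistability and coarse spaces commute with base change. We write $\bP(F)$ for the scheme of invertible quotients of $F$, and $\Theta=[\mathbb{A}^1/\Gm]$. Polynomials are compared by their values at $t\gg0$, and \emph{pure} means pure of dimension $d$. An open substack is \emph{saturated} if it is the preimage of an open subset of the good moduli space \cite{Alp}. For demi-normal and semi log canonical (slc) singularities we follow \cite{Kol13,Kol23}.

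\section{Decorated twisted maps to algebraic stacks}\label{sec:def}
In this section we introduce the domains, the decorations, and the homomorphisms which tie them together.

\subsection{Stable maps and twisted varieties}
A flat proper morphism $X\to B$ is \emph{locally stable} if its geometric fibers are connected slc varieties of dimension $d$, and the sheaves $\omega^{[i]}_{X/B}$ are flat and commute with base change. Let $W\to B$ be projective. A $B$-morphism $g\colon X\to W$ from a locally stable family is a \emph{stable map} if $K_{X/B}$ is $g$-ample.

We call a line bundle $A$ on $W$ \emph{sufficiently ample} if it is the $c$-th power of a relatively very ample one, with $c>2d$. By the cone theorem $K_{X/B}+g^*A$ is then relatively ample. Its volume on a fiber is the \emph{volume} of $g$.

\begin{Teo}[{\cite[Theorem 1.5]{DR}}; see \cite{Kol23} for the foundations]\label{thm:DR}
The stable maps of dimension $d$ and volume $v$ to a projective scheme $W$ form a proper Deligne--Mumford stack $\cK_{d,v}(W)$ with projective coarse space.
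\end{Teo}

For $W\to B$ projective we obtain a stack $\cK_{d,v}(W/B)$ which is proper over $B$. Indeed, locally $W\subset\bP^N_B$, and factoring through $W$ is a closed condition on $\cK_{d,v}(\bP^N)\times B$.

\begin{Def}
A \emph{twisted variety} is a proper demi-normal Deligne--Mumford stack $\cX$ whose coarse space $X$ is connected and slc, and such that $p\colon\cX\to X$ is an isomorphism over the smooth locus of $X$. A \emph{family} of twisted varieties is a flat proper morphism $\cX\to B$ with such geometric fibers and with locally stable coarse space.
\end{Def}

For $d=1$ these are the unmarked twisted curves of \cite{AV}. Twisted varieties are slc, by \cite[2.43]{Kol13} and the following lemma.

\begin{Lemma}\label{lem:crepant}
Let $\cX$ be a separated demi-normal Deligne--Mumford stack with demi-normal coarse space $p\colon\cX\to X$. Then $p$ is an isomorphism over the smooth locus of $X$ if and only if the generic stabilizers are trivial and $p^*\omega_X\to\omega_\cX$ is an isomorphism in codimension one.
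\end{Lemma}
\begin{proof}
Assume that the generic stabilizers are trivial. Over a codimension one node of $X$, the stack $\cX$ is nodal and its stabilizer preserves the two branches. On each branch $p$ is a cyclic cover, so a logarithmic generator of $\omega_X$ pulls back to a generator of $\omega_\cX$. This proves one implication.

For the other, let $U$ be an \'etale chart of $\cX$ over the smooth locus of $X$. The pull-back of a regular form has no poles, so it does not generate $\omega_U$ at a node. Thus $U$ is normal, and $U\to X$ is \'etale in codimension one. By purity it is \'etale. Then the inertia of $\cX$ is finite \'etale over this locus, hence trivial.
\end{proof}

\subsection{Decorated sheaves}
\begin{Notation}\label{not:target}
Let $\cM$ be a quotient stack of finite type with projective good moduli space $M$. Fix a vector bundle $\cV=\bigoplus_j\cV_j$ on $\cM$ on which the stabilizers act faithfully, and a trivialization of $\det\cV$. (One can take $\cV'\oplus\det(\cV')^{-1}$ for any faithful $\cV'$.) Let $V=\bigoplus V_j$ with $\dim V_j=n_j=\operatorname{rk}\cV_j$, and set
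\[
n=\sum n_j,\qquad G=\SL(V)\cap\prod\GL(V_j).
\]
The $G$-torsor $Y\to\cM$ of frames of $\cV$ is an algebraic space. It is cohomologically affine over $M$, hence affine over $M$. So $\cM=[Y/G]$ and $M=Y\git G$.
\end{Notation}

From now on \emph{graded} refers to the index $j$. Let $f\colon X\to M$ be a morphism of schemes and $\cE=\bigoplus\cE_j$ a graded coherent sheaf on $X$. Let
\[
\bH(\cE)=\spec_X\operatorname{Sym}\Bigl(\bigoplus\cE_j\otimes V_j^\vee\Bigr)
\]
be the scheme of graded homomorphisms $u\colon\cE\to V\otimes\cO$, and write
\[
(Y\times_M\bH(\cE))\git G=\spec_X\cA(\cE),\qquad \cA(\cE)=\bigoplus_{e\ge0}\cA_e(\cE),
\]
where $e$ is the degree in $u$. Observe that $\cA_0(\cE)=\cO_X$.

\begin{Def}
A \emph{decoration} of $\cE$ is a homomorphism of $\cO_X$-algebras $\tau\colon\cA(\cE)\to\cO_X$. We denote by $\cP_\tau\subset Y\times_M\bH(\cE)$ the preimage of the corresponding section of $\spec_X\cA(\cE)$, so that $\cP_\tau\git G=X$.
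\end{Def}

A lift $\phi\colon X\to\cM$ of $f$, together with a graded homomorphism $u\colon\cE\to\phi^*\cV$, is a section of $[(Y\times_M\bH(\cE))/G]$. So it induces a decoration.

The invariant $\det u$ gives a map $\det\tau\colon\bigotimes_j\wedge^{n_j}\cE_j\to\cO_X$. We say that $(\cE,\tau)$ is \emph{regular} at a point if near it each $\cE_j$ is locally free of rank $n_j$ and $\det\tau$ is an isomorphism. Over the regular locus $u$ is invertible on $\cP_\tau$, and $\cP_\tau$ is a $G$-torsor. Hence \emph{everywhere regular decorated sheaves are the same as lifts $\phi$ of $f$}, through $\cE=\phi^*\cV$.

Let $\cC_e$ be the coherent sheaf on $M$ of equivariant maps $Y\to(V^\vee)^{\otimes e}$. Sending $\nu\otimes x_1\otimes\dots\otimes x_e$ to the invariant function $\nu(y)(ux_1,\dots,ux_e)$ defines a surjection $f^*\cC_e\otimes\cE^{\otimes e}\to\cA_e(\cE)$. So $\tau$ is determined by tensors
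\[
\tau_e\colon f^*\cC_e\otimes\cE^{\otimes e}\to\cO_X,
\]
which are invariant under the diagonal action of the symmetric group.

\begin{Notation}\label{not:source}
Let $S$ be a proper Deligne--Mumford stack with projective coarse space. Let $Z\to S$ be a locally stable family, $f\colon Z\to M$ a morphism, and $\cO(1)$ a relatively very ample line bundle, with $\deg Z_s$ constant. The main cases are $S=\cK_{d,v}(M)$, polarized by a multiple of $K_{Z/S}+f^*A$, and $S=\spec\bC$.

We write the Hilbert polynomial of a sheaf $F$ on a fiber as
\[
P_F(t)=r(F)\frac{t^d}{d!}+\alpha(F)\frac{t^{d-1}}{(d-1)!}+\cdots.
\]
Fix Hilbert polynomials $P_j$ of multiplicity $n_j\deg Z_s$, and set $r=n\deg Z_s$. All graded sheaves $\cE$ on fibers will have $P_{\cE_j}=P_j$. Finally fix, as stability parameters, polynomials $\theta_j\in\bQ[t]$ of degree less than $d$.
\end{Notation}

Let $(\cE,\tau)$ be a decorated sheaf on a geometric fiber $Z_s$. A \emph{filtration} is a decreasing sequence of graded subsheaves $(F^w)_{w\in\mathbb Z}$, equal to $\cE$ for $w\ll0$ and to $0$ for $w\gg0$. It is \emph{saturated} if each $\cE/F^w$ is pure or zero. It is \emph{compatible} if
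\begin{equation}\label{eq:compatible}
\tau_e(f^*\cC_e\otimes F^{w_1}\otimes\dots\otimes F^{w_e})=0\quad\text{whenever } w_1+\dots+w_e>0.
\end{equation}
As $Z_s$ is reduced, this can be checked at the generic points, where $\cE$ has rank at most $r$. Fix $e_0$ such that $\cA(\bigoplus_j\cO_M^{r})$ is generated in degrees at most $e_0$. A monomial of positive weight has a factor of positive weight, so it suffices to check \eqref{eq:compatible} for $e\le e_0$. We set
\[
\rho_j(F)=\sum_w w\,r(\operatorname{gr}^w\cE_j),\qquad \rho(F)=\sum_j\rho_j(F),
\]
\[
\wt_F(t)=\sum_w wP_{\operatorname{gr}^w\cE}(t)-\sum_j\rho_j(F)\theta_j(t)=\rho(F)\frac{t^d}{d!}+\delta(F)t^{d-1}+\cdots.
\]

\begin{Def}
We call $(\cE,\tau)$ \emph{semistable} if $\cE$ is pure and $\wt_F\le0$ for every compatible filtration. We denote by $\cD$ the stack whose objects over $B\to S$ are the $B$-flat decorated sheaves on $Z_B$ with semistable geometric fibers. Its closed points are called \emph{polystable}. A lift $Z_s\to\cM$ of $f$ is semistable or polystable if its decorated sheaf is.
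\end{Def}

Saturating a filtration of a pure sheaf preserves compatibility and the $\rho_j$, and does not decrease $\wt_F$. So only saturated filtrations matter.

Let $\cR_j\subset\cE_j$ consist of the local sections $x$ with $\tau_e(f^*\cC_e\otimes x\otimes\cE^{\otimes(e-1)})=0$ for $1\le e\le e_0$. We call $\cR=\bigoplus\cR_j$ the \emph{radical}. The \emph{radical filtration} $F^0=\cE$, $F^1=\cR$, $F^2=0$ is compatible, and has $\rho=r(\cR)$. It is saturated if $\cE$ is pure.

\begin{Lemma}\label{lem:generic}
Let $(\cE,\tau)$ be a pure decorated sheaf on $Z_s$.
\begin{enumerate}
\item If $\cR=0$, for instance if $(\cE,\tau)$ is semistable, then $(\cE,\tau)$ is regular at every generic point $\eta$ of $Z_s$.
\item Assume that it is regular at each $\eta$, and so defines points $\phi(\eta)$ of $\cM$. Then $\rho(F)\le0$ for every compatible $F$. If $\rho(F)=0$, then each $F_\eta$ is induced by a morphism $\Theta_\eta\to\cM$ sending $1$ to $\phi(\eta)$.
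\end{enumerate}
\end{Lemma}
\begin{proof}
(1) Let $(y,u)$ be a geometric point of $\cP_\tau$ over $\eta$. The kernel of $u$ lies in the radical, so $u$ is injective. Thus $\cE_j$ has rank at most $n_j$ at every $\eta$. Since $r(\cE_j)=n_j\deg Z_s$, equality holds, and $u$ is an isomorphism.

(2) Since $\det\tau\neq0$, the weights of $F_\eta$ have non-positive sum. If $\rho(F)=0$, all these sums vanish. The $G$-torsors over a field are trivial, so we may choose $(y,u)$ rational over $\eta$. Then $u(F_\eta)$ is the weight filtration of a cocharacter $\lambda$ of $G_\eta$.

Condition \eqref{eq:compatible} says that $\nu(\lambda(t)y)$ has a limit as $t\to0$, for each $\nu\in\cC_e$. Every irreducible representation of $G$ occurs in a tensor power of $V^\vee$, so $\lambda(t)y$ has a limit in $Y$. This gives the morphism $\Theta_\eta\to[Y/G]$.
\end{proof}

\begin{EG}
Let $\cM=\cB\Gm$, let $\cV$ be the sum of the universal line bundle and its dual, and let $\theta_j=0$. Let $L$ be a line bundle of degree zero on a nodal curve, and $C$ a subcurve meeting its complement in $k$ points. The cocharacter equal to $1$ on $C$ and to $0$ elsewhere has weight $2\deg L|_C-k$. This gives the basic inequality of \cite{Cap} in degree zero.
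\end{EG}

\subsection{Complete homomorphisms}
The stack $[\cP_\tau/G]$ maps to $\cM$, but it can have infinite stabilizers. We now remove them. Fix non-negative integers $\ba=(a_1,\dots,a_{n-1})$, and consider the fiber product over $X$
\[
\bX(\cE)=\bH(\cE)\times\prod_{a_i>0}\bP(\wedge^i\cE\otimes\wedge^iV^\vee),
\]
with its $G$-linearized line bundle $\cO(\ba)=\boxtimes\,\cO(a_i)$.

If each $\cE_j$ is locally free of rank at least $n_j$, let $\widetilde\bH(\cE)\subset\bX(\cE)$ be the schematic closure of the graph of $u\mapsto([\wedge^iu])_i$ over the locus of surjective $u$. In general, choose locally a surjection $\cF\to\cE$ from a sheaf of this kind, and set $\widetilde\bH(\cE)=\widetilde\bH(\cF)\cap\bX(\cE)$.

This does not depend on $\cF$. Any two choices are dominated by a third, so consider a surjection $\cF'\to\cF$. A local splitting defines a retraction onto $\bX(\cF)$ of a neighbourhood of it in $\bX(\cF')$. The retraction sends a dense open part of one graph to the other, so $\widetilde\bH(\cF')\cap\bX(\cF)=\widetilde\bH(\cF)$. Hence $\widetilde\bH(\cE)$ is globally defined and commutes with base change.

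\begin{Def}
Let $\phi\colon X\to\cM$ be a lift of $f$. A \emph{complete homomorphism} from $\cE$ to $\phi^*\cV$ is a section of $[(Y\times_M\widetilde\bH(\cE))^{\rm ss}/G]\to X$ lying over $\phi$. Semistability is taken with respect to $\cO(\ba)$, relative to $X$.
\end{Def}

We call $\ba$ \emph{generic} if, for every graded vector space $H$, the semistable points of $Y\times\widetilde\bH(H)$ have finite stabilizers.

\begin{Lemma}\label{lem:cut}
Every $\ba$ with positive entries which avoids a certain finite union of hyperplanes is generic.
\end{Lemma}
\begin{proof}
Let $T\subset G$ be the diagonal torus, and $x=(y,u,([u_i])_i)$ a point. The identity component $T_x$ of its stabilizer in $T$ is determined by the weights occurring in $y$, $u$ and the $u_i$. Here we use equivariant embeddings of $Y$ in representations, over the members of a finite affine cover of $M$. The torus $T_x$ acts on the line spanned by $u_i$ through a character $\chi_i$, which is the restriction of a weight of $\wedge^iV$. So there are finitely many possibilities for $(T_x,\chi_1,\dots,\chi_{n-1})$, independently of $H$.

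We claim that if all the $\chi_i$ are trivial, then so is $T_x$. Write $(u,([u_i]))$ as the limit of a generically surjective $u(t)$ over $\bC[\![t]\!]$. Let $t^{e_1},\dots,t^{e_n}$ be the elementary divisors of $u(t)$, with $e_1\le\dots\le e_n$. By Smith's normal form there is a basis $v_1,\dots,v_n$ of $V$ such that the image $U_i$ of $u_i$ is spanned by the $v_{k_1}\wedge\dots\wedge v_{k_i}$ with $e_{k_1}+\dots+e_{k_i}$ minimal.

An element $\gamma\in T_x$ acts trivially on all the $U_i$, and on $U_n=\wedge^nV$. Let $V'\subset V''$ be consecutive steps of the flag defined by the $e_k$, with $\dim V'=i$. Then $U_i=\det V'$ and $U_{i+1}=\det V'\otimes(V''/V')$. Therefore $\gamma$ preserves the flag and acts trivially on its graded pieces. It is unipotent and semisimple, hence trivial.

So we can choose $\ba$, outside finitely many hyperplanes, with $\sum a_i\chi_i\ne0$ whenever $T_x\neq1$. Then no such $x$ is semistable. Suppose a semistable point had infinite stabilizer. So would the closed semistable orbit in its orbit closure. That stabilizer is reductive, so it would contain a non-trivial torus, conjugate to a subtorus of $T$. This is a contradiction.
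\end{proof}

We fix a generic $\ba$. If $\cM$ is Deligne--Mumford, one can take $\ba=0$.

\begin{Prop}\label{prop:W}
Let $(\cE,\tau)$ be any decorated sheaf on a scheme $X$ of finite type, and let
\[
\cW=\bigl[(\cP_\tau\times_{\bH(\cE)}\widetilde\bH(\cE))^{\rm ss}/G\bigr].
\]
\begin{enumerate}
\item $\cW$ is a Deligne--Mumford stack, proper over $X$, with a representable morphism to $\cM$. Its formation commutes with base change.
\item A power of $\cO(\ba)$ descends to the coarse space $W$, and is ample over $X$.
\item Over the regular locus, $\cW\to X$ is an isomorphism and $\cO(\ba)$ is canonically trivial.
\end{enumerate}
\end{Prop}
\begin{proof}
The scheme $\cP_\tau\times_{\bH(\cE)}\widetilde\bH(\cE)$ is projective over $\cP_\tau$, so its GIT quotient $W$ is projective over $\cP_\tau\git G=X$. Locally on $X$, this scheme is closed in a base change of some $Y\times\widetilde\bH(H)$. Hence all semistable points have finite stabilizers, and $\cW\to W$ is a proper coarse space. Over the regular locus $u$ is invertible. There the scheme equals the torsor $\cP_\tau$, and the $\wedge^iu$ give an invariant trivialization of $\cO(\ba)$.
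\end{proof}

\subsection{Decorated twisted maps}
\begin{Def}\label{def:dtm}
A \emph{decorated twisted map} over a scheme $B\to S$ consists of an object $(\cE,\tau)$ of $\cD(B)$, a family of twisted varieties $\cX\to B$, a $B$-morphism $\pi\colon\cX\to Z_B$, a representable morphism $\phi\colon\cX\to\cM$ lifting $f\circ\pi$, and a complete homomorphism from $\pi^*\cE$ to $\phi^*\cV$. We require that:
\begin{enumerate}
\item the complete homomorphism induces the decoration $\pi^*\tau$;
\item $K_{\cX/B}+b\,\cO(\ba)$ is $\pi$-ample on the coarse space for $b\gg0$;
\item on each geometric fiber, $\pi$ is an isomorphism over the generic points of its target.
\end{enumerate}
\end{Def}

Thus $\cX$ is obtained from $Z$ by modifying it and attaching components over a nowhere dense subset. By (1), the maps $\pi$, $\phi$ and the complete homomorphism amount to a single representable morphism $g\colon\cX\to\cW$. Condition (2) says that $g$ induces a stable map on coarse spaces.

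\section{Compactifying maps I: decorated sheaves}\label{sec:sheaves}
This section is devoted to the following result.

\begin{Teo}\label{thm:sheaves}
The stack $\cD$ is algebraic, of finite type, and has a projective good moduli space $D$. A semistable $(\cE,\tau)$ is polystable if every saturated compatible filtration with $\wt_F=0$ is the weight filtration of a cocharacter of $\operatorname{Aut}(\cE,\tau)$.
\end{Teo}

Our constructions commute with base change on $S$. In the estimates we may therefore replace $S$ with an affine \'etale cover, and assume $Z\subset\bP^N_S$. All constants are independent of $s$.

The decorations of a graded sheaf $\cE$ on $Z_B$ are represented by an affine $B$-scheme of finite type. Indeed, since $Z_B\to B$ is flat and projective, the homomorphisms from a coherent sheaf to $\cO_{Z_B}$ form a linear $B$-scheme. We apply this to a sum of finitely many $\cA_e(\cE)$, with $e>0$, which generates $\cA(\cE)$. The relations cut out a closed subscheme.

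\subsection{Boundedness}
Let $N_k$ be the normalizations of the components of a geometric fiber $Z_s$, and $\mathfrak c$ the conductor. For a sheaf $F$ on $Z_s$, let $F_{(k)}$ be its pull-back to $N_k$ modulo torsion.

\begin{Lemma}\label{lem:degree}
There is a constant $C$ with the following property. If $F$ is a pure sheaf on $Z_s$, and $F'_k$ are torsion free sheaves on $N_k$ with $\mathfrak c\cdot\bigoplus F'_k\subset F\subset\bigoplus F'_k$, then
\[
\Bigl|\alpha(F)-\sum_k\deg F'_k\Bigr|\le C\,r(F).
\]
This applies to $F'_k=F_{(k)}$. If $F$ is a saturated subsheaf of a pure sheaf $\cE$, it also applies to the saturations $F_k'$ of $F_{(k)}$ in $\cE_{(k)}$.
\end{Lemma}
\begin{proof}
By noetherian induction on $S$, the $N_k$ form a bounded family, and there is a $c$ such that on each fiber $\mathfrak c(c)$ has a section which is not a zero divisor. Then
\[
\sum P_{F'_k}(t-c)\le P_F(t)\le\sum P_{F'_k}(t).
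\]
Now use $\alpha(F_k')=\deg F_k'+\operatorname{rk}(F_k')\,\alpha(\cO_{N_k})$. In the last case, $F=\cE\cap\bigoplus F'_k$ and $\mathfrak c\cdot\bigoplus\cE_{(k)}\subset\cE$.
\end{proof}

We call a pure decorated sheaf \emph{slope semistable} if $\delta(F)\le0$ for every compatible $F$ with $\rho(F)=0$. We do not assume that its radical vanishes.

\begin{Prop}\label{prop:bounded}
The slope semistable decorated sheaves form a bounded family.
\end{Prop}
\begin{proof}
Normalize slopes on $N_k$ so that $\cO(1)$ has slope $1$. The Harder--Narasimhan filtration of $\cE_{(k)}$ for slope stability is graded. Choose a homogeneous basis $(x_{k,i})_i$ of the generic fiber adapted to it, and let $\mu_{k,i}$ be the slope of the factor to which $x_{k,i}$ belongs. On vectors $w=(w_{k,i})$ we use the scalar product $\langle w,w'\rangle=\sum\deg(N_k)w_{k,i}w'_{k,i}$. Let $\sigma$ be the rational polyhedral cone defined by:
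\begin{enumerate}[(a)]
\item $w_{k,i}\ge w_{k,i'}$ whenever $\mu_{k,i}\ge\mu_{k,i'}$;
\item $w_{k,i_1}+\dots+w_{k,i_e}\le0$ whenever $e\le e_0$ and $\tau_e(f^*\cC_e\otimes x_{k,i_1}\otimes\dots\otimes x_{k,i_e})\ne0$;
\item $\langle w,(1,\dots,1)\rangle=0$.
\end{enumerate}

The vector $\mu$ satisfies (a), and it satisfies (c) up to a bounded error by Lemma \ref{lem:degree}. For (b), choose $c$ such that the sheaves $f^*\cC_e(c)$ with $e\le e_0$ are globally generated on all fibers. A tuple as in (b) gives a non-zero map to $\cO_{N_k}(c)$ from the tensor product of the corresponding steps of the Harder--Narasimhan filtration. Tensor products of slope semistable sheaves on $N_k$ are slope semistable modulo torsion \cite[Theorem 3.1.4]{HuL}. Hence $\mu_{k,i_1}+\dots+\mu_{k,i_e}\le c$.

Only finitely many systems (a)--(c) can occur. By Hoffman's bound on approximate solutions of linear inequalities \cite{Hof}, there is a rational $w\in\sigma$ with $|w-\mu|$ bounded by a uniform constant. For $\ell$ divisible enough, give $x_{k,i}$ the weight $\ell w_{k,i}$. This defines a saturated compatible filtration $F$ with $\rho(F)=0$, and with a bounded number of distinct terms. By (a), on each $N_k$ these terms are generically steps of the Harder--Narasimhan filtration. So Lemma \ref{lem:degree} gives
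\[
0\ge\frac{(d-1)!}{\ell}\,\delta(F)\ge\langle w,\mu\rangle-C'|w|\ge|w|^2-C''|w|
\]
for uniform constants $C'$ and $C''$. Therefore $w$ and $\mu$ are bounded.

By Lemma \ref{lem:degree} again, $\alpha(F')/r(F')$ is bounded above for all non-zero $F'\subset\cE$. So the sheaves $\cE$ are bounded \cite[Theorem 3.3.7]{HuL}, and then so are their decorations.
\end{proof}

\subsection{Test filtrations}
Consider a flag $0\ne F_1\subsetneq\dots\subsetneq F_k=\cE$ of saturated graded subsheaves of a pure decorated sheaf. Here $k\le r$. The weights $w_1\ge\dots\ge w_k$ which make it compatible form a rational polyhedral cone, and by the choice of $e_0$ only finitely many cones occur. Fix $w_0\ge1$ such that all of them are generated by integral vectors with entries in $[-w_0,w_0]$.

A \emph{test filtration} is a saturated compatible filtration with weights in $[-w_0,w_0]$. Every saturated compatible filtration $F$ is a positive linear combination of test filtrations supported on the same flag, and each term of $F$ is a term of one of them. The quantities $\rho_j$, $\delta$ and $\wt$ are linear in the weights. For a test filtration and an additive function $\chi$ on sheaves, we have
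\begin{equation}\label{eq:abel}
\sum_ww\,\chi(\operatorname{gr}^w\cE)=\sum_{-w_0<w\le w_0}\chi(F^w)-w_0\,\chi(\cE).
\end{equation}

By \eqref{eq:abel} and Proposition \ref{prop:bounded}, $\delta$ is bounded above on the test filtrations of slope semistable decorated sheaves. The radicals of the members of a bounded family are bounded, so $\delta$ is also bounded below on their radical filtrations. Fix an integer $\kappa$ larger than the absolute values of both bounds, and set
\[
\wt^\kappa_F(t)=\wt_F(t)-\rho(F)\Bigl(\frac{t^d}{d!}-\kappa t^{d-1}\Bigr)=\bigl(\kappa\rho(F)+\delta(F)\bigr)t^{d-1}+\cdots.
\]

\begin{Lemma}\label{lem:kappa}
A pure decorated sheaf is semistable if and only if $\wt^\kappa_F\le0$ for all test filtrations. In this case, a test filtration with $\wt^\kappa_F=0$ has $\wt_F=0$.
\end{Lemma}
\begin{proof}
If the sheaf is semistable, then $\rho(F)\le0$. When $\rho(F)=0$ we have $\wt_F^\kappa=\wt_F$. When $\rho(F)<0$ we have $\wt_F^\kappa<0$, by the choice of $\kappa$.

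Conversely, assume the inequality for test filtrations. By linearity it holds for all saturated compatible filtrations, so the sheaf is slope semistable. A non-zero radical would give $\kappa\rho+\delta>0$, so $\cR=0$. By Lemma \ref{lem:generic} every saturated compatible $F$ has either $\rho(F)<0$, or $\rho(F)=0$ and $\wt_F=\wt^\kappa_F$. In both cases $\wt_F\le0$.
\end{proof}

\subsection{The GIT construction}
We use two standard facts. By Grothendieck's lemma \cite[Lemma 1.7.9]{HuL}, in a bounded family of pure sheaves, the saturated subsheaves with $\alpha$ bounded below form a bounded family. The Le Potier--Simpson estimate \cite[Corollary 3.3.8]{HuL} gives the following.
\begin{enumerate}
\item[(LS)] Consider the pure sheaves $F$ on $\bP^N$ with $r(F)\le r$ whose subsheaves have slope $\alpha/r$ at most a given constant. There is a $c_1$ such that for $m\gg0$ they all satisfy $h^0(F(m))\le r(F)m^d/d!+c_1m^{d-1}$. For each $c_2$ there is a $c_3$ such that for $m\gg0$ those with $\alpha(F)\le-c_3$ all satisfy $h^0(F(m))\le r(F)m^d/d!-c_2m^{d-1}$.
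\end{enumerate}

\begin{proof}[Proof of Theorem \ref{thm:sheaves}]
We take $m\gg0$. It will be subject to finitely many conditions, concerning bounded families which do not depend on $m$.

\textbf{Step 1.} We construct a parameter space and a linearization.

Let $H=\bigoplus H_j$ with $\dim H_j=P_j(m)$, and let $\Gamma=\prod\GL(H_j)$. Consider the relative Quot scheme of graded quotients $H\otimes\cO(-m)\to\cE$ with Hilbert polynomials $P_j$. Let $Q$ be the schematic closure of the open locus of pure quotients, and $R\to Q$ the scheme of decorations of the universal quotient.

The scheme $R$ is closed in $Q\times_SR_0$, where $R_0\to S$ is the affine scheme of decorations of $H\otimes\cO(-m)$. The scalars of $\Gamma$ contract $R_0$ to its zero section, so $R_0\git\Gamma=S$. Hence any GIT quotient of $R$ for a linearized line bundle coming from a relatively ample one on $Q$ is projective over $S$.

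Let $L_j(l)$ be the determinant of the cohomology of $\cE_j(l)$ on $Q$, and let $\Delta_j$ be the $d$-th finite difference of $l\mapsto L_j(l)$ at $0$. On a fiber $Q_s$ the $(d+1)$-st difference vanishes, because $d+1$ general hyperplanes have no common point on $Z_s$. So on $Q_s$ the class $\Delta_j$ is the limit of $d!\,L_j(l)/l^d$, and it is nef. Fix $l$ such that $\sum L_j(l)$ is relatively ample. Put
\[
q_j=\frac{m^d}{d!}+\theta_j(m)-\kappa m^{d-1}>0,
\]
\[
L=\sum_jq_j\Delta_j-\det H+\epsilon\sum_j\bigl(L_j(l)-\theta_j(l)\Delta_j\bigr).
\]
For small rational $\epsilon>0$ this is a relatively ample $\Gamma$-linearized $\bQ$-line bundle.

\textbf{Step 2.} We compute the Hilbert--Mumford weights.

Let $x=(H\otimes\cO(-m)\to\cE,\tau)$ be a geometric point of $R$, and $\lambda$ a cocharacter of $\Gamma$. Let $H^w$ be the sum of the weight spaces of weight at least $w$, and $F_\lambda^w\subset\cE$ the subsheaf that it generates. The limit of $\lambda(t)x$ exists if and only if it exists in $R_0$, that is, if and only if $F_\lambda$ is compatible. We then call $\lambda$ \emph{admissible}. The limiting sheaf is the associated graded of $F_\lambda$, so the weight of $L$ at the limit is
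\begin{equation}\label{eq:HM}
\Phi(\lambda)+\epsilon\wt_{F_\lambda}(l),\qquad \Phi(\lambda)=\sum_jq_j\rho_j(F_\lambda)-\sum_ww\dim(H^w/H^{w+1}).
\end{equation}
The point $x$ is $L$-semistable if and only if \eqref{eq:HM} is non-negative for all admissible $\lambda$ \cite{GHH}.

Fix an ordered homogeneous basis of $H$. The admissible $\lambda$ which are diagonal in it, with non-increasing weights, are the lattice points of a rational polyhedral cone. On this cone $\Phi$ and $\wt_{F_\lambda}(l)$ are linear. The subsheaves generated by subspaces of $H$ have finitely many Hilbert polynomials. So, as $x$ and the basis vary, only finitely many cones and linear forms occur. Fix generators of these cones, and take $\epsilon$ so small that \eqref{eq:HM} has the sign of $\Phi$ on each generator where $\Phi\ne0$. In particular, if $x$ is $L$-semistable then $\Phi(\lambda)\ge0$ for all admissible $\lambda$.

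\textbf{Step 3.} If $x$ is $L$-semistable, then $(\cE,\tau)$ is semistable and $H\to H^0(\cE(m))$ is an isomorphism.

Since $\cE_j$ deforms to a pure sheaf on $\bP^N$, there is a pure sheaf $\cE_j^+$ with Hilbert polynomial $P_j$, and a map $\cE_j\to\cE_j^+$ whose kernel has dimension less than $d$ \cite[Proposition 4.4.2]{HuL}. Let $\cG$ be the last Harder--Narasimhan quotient of $\cE_j^+$ for slope stability, and let $H'=\ker(H_j\to H^0(\cG(m)))$. Give weight $-1$ to a complement of $H'$ in $H_j$, and weight $0$ to $H'$ and to the other summands of $H$. This is admissible, as there are no positive weights. It has $\rho_j\le-r(\cG)$, so $\Phi\ge0$ gives
\[
h^0(\cG(m))\ge\dim(H_j/H')\ge q_j\,r(\cG).
\]
By (LS), $\alpha(\cG)$ is bounded below independently of $m$. So the sheaves $\cE_j^+$ lie in a bounded family independent of $m$, and we may assume that they are $m$-regular.

The kernel $H''$ of $H\to H^0(\cE^+(m))$ generates a subsheaf of $\cE$ which vanishes at the generic points. Giving weight $1$ to $H''$ and $0$ to a graded complement is therefore admissible, with $\Phi=-\dim H''$. Hence $H''=0$, and $H\cong H^0(\cE^+(m))$ by counting dimensions. Then $\cE\to\cE^+$ is surjective, so it is an isomorphism.

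Suppose that $\wt_F^\kappa>0$ for a test filtration $F$. Then $\delta(F)\ge-\kappa w_0r$. The numbers $\alpha(F^w)$ are bounded above, so by \eqref{eq:abel} they are also bounded below. By Grothendieck's lemma such filtrations form a bounded family independent of $m$. We may thus assume that their terms are $m$-regular and that $\wt_F^\kappa(m)>0$. A cocharacter with $H^w=H^0(F^w(m))$ is then admissible, and has $\Phi=-\wt^\kappa_F(m)<0$. This is impossible, so $(\cE,\tau)$ is semistable by Lemma \ref{lem:kappa}.

\textbf{Step 4.} Let $(\cE,\tau)$ be semistable. By Proposition \ref{prop:bounded} we may assume that $\cE$ is $m$-regular, so an isomorphism $H\cong H^0(\cE(m))$ defines a point $x$. We show that $\Phi(\lambda)\ge0$ for all admissible $\lambda$. We also show that equality implies
\begin{equation}\label{eq:equality}
F_\lambda\text{ is saturated},\qquad H^w=H^0(F_\lambda^w(m)),\qquad\wt_{F_\lambda}=0.
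\end{equation}

For a graded subsheaf $F'\subset\cE$ and a filtration $F$, put
\[
\psi(F')=\sum_jq_jr(F'_j)-h^0(F'(m)),\qquad\Psi(F)=\sum_ww\bigl(\psi(F^w)-\psi(F^{w+1})\bigr).
\]
Let $F$ be a test filtration, so that $\Psi(F)=\sum_{-w_0<w\le w_0}\psi(F^w)-w_0\psi(\cE)$. We have $\psi(\cE)=O(m^{d-1})$, and by (LS) each $\psi(F^w)$ is bounded below by a fixed multiple of $m^{d-1}$. By the second part of (LS), there is a $c_3>0$ such that $\Psi(F)>0$ as soon as some $\alpha(F^w)\le-c_3$.

The remaining test filtrations form a bounded family. For them we may assume that the terms are $m$-regular, and that $\wt_F^\kappa(m)$ has the sign of $\wt_F^\kappa$. Then $\Psi(F)=-\wt^\kappa_F(m)\ge0$. By Lemma \ref{lem:kappa} and linearity, we conclude that $\Psi(F)\ge0$ for every saturated compatible $F$. If equality holds, then the terms of $F$ are $m$-regular and $\wt_F=0$.

Now let $F$ be the saturation of $F_\lambda$. Since $H^w\subset H^0(F^w(m))$, we have $\Phi(\lambda)\ge\Psi(F)\ge0$. If $\Phi(\lambda)=0$, then $H^w=H^0(F^w(m))$ for all $w$. These spaces generate the $m$-regular sheaves $F^w$, so $F=F_\lambda$ and \eqref{eq:equality} holds.

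\textbf{Step 5.} We conclude.

Let $x$ be as in Step 4. On each generator of a cone of Step 2, either $\Phi$ and \eqref{eq:HM} are both positive, or they both vanish. So $x$ is $L$-semistable, and every admissible $\lambda$ of weight zero satisfies \eqref{eq:equality}. Together with Step 3, this gives $\cD=[R^{\rm ss}/\Gamma]$. The quotient $R^{\rm ss}\git\Gamma$ is projective over the Deligne--Mumford stack $S$. Its coarse space $D$ is projective, and is a good moduli space for $\cD$.

If the orbit of $x$ is not closed in $R^{\rm ss}$, some $\lambda$ has a limit in $R^{\rm ss}$ outside of it. This $\lambda$ has weight zero, so it satisfies \eqref{eq:equality}. Suppose that $F_\lambda$ is the weight filtration of a cocharacter of $\operatorname{Aut}(\cE,\tau)$. Then $\lambda$ defines the same filtration of $H$ as a cocharacter fixing $x$, so its limit lies in the orbit of $x$. This contradiction proves the last assertion.
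\end{proof}

\section{Compactifying maps II: twisted varieties}\label{sec:twisted}
In this section we study stable maps to stacks such as the one in Proposition \ref{prop:W}. We need that they form a proper stack, and that it carries a natural ample line bundle.

\subsection{Lifting stable maps}
Let $B$ be a scheme of finite type and $\cW\to B$ a proper Deligne--Mumford stack. Assume that its coarse space $W$ is projective over $B$, with a sufficiently ample line bundle $A$. Let $\cU$ be a \emph{generating sheaf}, that is, a vector bundle on $\cW$ whose fibers contain all the irreducible representations of the stabilizers \cite{OS}.

A \emph{twisted stable map} is a representable morphism $g\colon\cX\to\cW$ from a family of twisted varieties which induces a stable map $X\to W$. Its \emph{type} consists of the volume $v$ and the Hilbert polynomial of $p_*g^*\cU^\vee$ with respect to $K_X+A$. The type is locally constant in families.

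\begin{Prop}\label{prop:twisted}
The twisted stable maps of dimension $d$ and fixed type form a Deligne--Mumford stack, which is proper and quasi-finite over $\cK_{d,v}(W/B)$.
\end{Prop}

As in \cite{AV,AK}, the limits are found by normalizing after a base change.

\begin{proof}
Pulling back to a chart of $\cK_{d,v}(W/B)$, we may assume that $B$ is affine and that a stable map $X\to W$ is given. Let $\cW'=\cW\times_WX$, which has coarse space $X$. A twisted stable map over $X\to W$ is a finite morphism $\cX\to\cW'$, hence a $B$-flat coherent algebra on $\cW'$. These algebras form an algebraic stack, locally of finite type and with affine diagonal \cite{Lie}.

\textbf{Step 1.} Twisted stable maps form an open substack.

The following conditions on the fibers are open: $\cO_X\to p_*\cO_\cX$ is an isomorphism; the generic stabilizers are trivial; $\cX$ is demi-normal \cite[10.42]{Kol23}. Assume them. Consider the open subset of $\cX$ where both families are Gorenstein and $p^*\omega_{X/B}\to\omega_{\cX/B}$ is an isomorphism. It commutes with base change. By Lemma \ref{lem:crepant}, the remaining condition is that its complement has fibers of dimension at most $d-2$. This is open too.

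\textbf{Step 2.} Those of fixed type form a stack of finite type.

Choose a finite surjection $W''\to\cW$ from a scheme \cite[Theorem 2.7]{EHKV}. The pull-back of $A$ is ample, so on $W''$ the bundle $\cU^\vee$ is a subbundle of a sum of copies of $A^{\otimes c}$, for some $c$. Polarize $X$ by a very ample multiple of $K_{X/B}+A$.

Let $g\colon\cX\to\cW$ lie over a geometric fiber $X_b$. The sheaf $F=p_*g^*\cU^\vee$ is pure. Let $F'\subset F$, and let $N_k$ be a normalized component of $X_b$. Some normalized component $N''$ of $\cX\times_\cW W''$ is finite and surjective over $N_k$. On $N''$, the pull-back of $F'$ maps to a sum of copies of $A^{\otimes c}$, injectively at the generic point. So the slope of $F'_{(k)}$ is at most that of $A^{\otimes c}|_{N_k}$. By Lemma \ref{lem:degree}, applied to $X\to B$, the ratios $\alpha(F')/r(F')$ are bounded above. The Hilbert polynomial of $F$ is fixed, so the sheaves $F$ are bounded.

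As $\cU$ is generating, $\cO_\cX$ is a quotient of $\cU\otimes F$ on $\cW'$. So it is a quotient of a fixed sum of copies of $\cU(-m)$. The quotients of our type form a scheme of finite type \cite[\S6]{OS}, and so do the algebra structures on them.

\textbf{Step 3.} We check the valuative criteria.

Let $B$ be the local scheme of a smooth curve, with uniformizer $t$, and let $\cX^*$ be a twisted stable map over the generic point. A $t$-torsion free ring which is reduced modulo $t$ is integrally closed in its localization at $t$. So the only possible extension is the normalization $\cX$ of $\cW'$ in $\cX^*$. This proves separatedness. The diagonal is then finite, so the stack is Deligne--Mumford.

The stack $\cX$ is finite over $\cW'$ and flat over $B$. Its coarse space is $X$, because $\cO_X$ is integrally closed in $\cO_X[1/t]$. Since $\cO_\cX$ is integrally closed in $\cO_\cX[1/t]$, the central fiber $\cX_0$ has no embedded points, and $\cX$ is regular at its generic points. Over a generic point of $X_0$, the stack $\cX$ is therefore a root stack of $t$. Extract a sufficiently divisible root of $t$ and form $\cX$ again. Then $p$ is an isomorphism over these points, and $\cX_0$ is reduced.

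It follows that $\cX$ is demi-normal. By Lemma \ref{lem:crepant} on the generic fiber,
\[
K_\cX+\cX_0=p^*(K_X+X_0).
\]
As $(X,X_0)$ is slc, so is $(\cX,\cX_0)$ \cite[2.43]{Kol13}. Hence $\cX_0$ is slc, and in particular demi-normal \cite[2.3]{Kol23}. Near a smooth point of $X_0$ the scheme $X$ is regular, and $p$ is an isomorphism in codimension one. By purity it is an isomorphism there. So $\cX$ is a family of twisted varieties.

\textbf{Step 4.} There are finitely many twisted stable maps over a given $X\to W$, when $B=\spec\bC$.

Choose a dense smooth open $U\subset X$ over which $\cW'_{\rm red}$ is an \'etale gerbe. Each $\cX$ restricts to a section of this gerbe. The components of $U$ have finitely generated fundamental groups, so there are finitely many sections up to isomorphism.

The section determines the normalization $\cX^\nu\to\cW'$. It also determines the conductor, which is the reduced preimage of the double locus of $X$. The stack $\cX$ is recovered from an involution of the normalized conductor \cite[5.3]{Kol13}, and this involution commutes with the map to $\cW'$. A reduced stack which is finite over $\cW'$ has finitely many automorphisms over $\cW'$. This finishes the proof.
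\end{proof}

\subsection{The CM line bundle}
For a family of stable maps $g\colon X\to W$ over $B$, let
\[
\Lambda=\langle K_{X/B}+g^*A\rangle^{d+1}
\]
be the Deligne pairing. It is a $\bQ$-line bundle on $B$, compatible with base change.

\begin{Lemma}\label{lem:CM}
For a projective scheme $W$, the class $\Lambda$ is ample on the coarse space of $\cK_{d,v}(W)$.
\end{Lemma}
\begin{proof}
We may assume that $W=\bP^N$ with $N\ge2$, and $A=\cO(c)$. It suffices to prove ampleness on a normal projective variety $B$ which is finite over $\cK_{d,v}(W)$. We use \cite[Theorem 1.2]{PX}: for a family of stable pairs over $B$ in which each fiber is isomorphic to finitely many others, the top Deligne pairing of the relative log canonical class is ample.

Let $\Pi=|\cO_{\bP^N}(2c)|$, and let $E\subset X\times\Pi$ be the pull-back of the universal hypersurface. Let $E'\subset\Pi$ be a smooth hypersurface of large degree. Both $E$ and $X\times E'$ are smooth over $X$, so each defines a family of slc pairs. Hence so does their average
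\[
\bigl(X\times\Pi,\ \tfrac12E+\tfrac12(X\times E')\bigr)\longrightarrow B.
\]
Its relative log canonical class is the sum of $K_{X/B}+g^*A$ and an ample class of $\Pi$. So this is a family of stable pairs, and its top Deligne pairing is a positive multiple of $\Lambda$.

Suppose that infinitely many fibers are isomorphic. Then the family of pairs becomes trivial on a smooth connected curve $C$ with a non-constant map to $B$. Choose a trivialization $X_0\times\Pi\times C\to X_C\times\Pi$ which is the identity over a point $0\in C$. By the rigidity lemma, it is the product of a trivialization of $X_C$ and a family of automorphisms of $\Pi$. These automorphisms preserve $E'$, so they lie in a finite group and are the identity. Hence $E$ is constant along $C$. Since $E$ determines $g$, the map $C\to\cK_{d,v}(W)$ is constant, a contradiction.
\end{proof}

\section{Proof of the main theorem}\label{sec:proof}
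We keep Notations \ref{not:target} and \ref{not:source}. Proposition \ref{prop:W}, applied on charts of $\cD$ to the universal decorated sheaf, gives
\[
\cW\longrightarrow W\longrightarrow Z\times_S\cD\longrightarrow\cD.
\]
Since $\cD$ is of finite type, we can fix positive integers $b,c$ such that $\cO(\ba)^{\otimes b}\otimes\cO_Z(c)$ descends to a line bundle $A$ on $W$ which is sufficiently ample over $\cD$. The stabilizers of $\cW$ over $\cD$ have bounded order and act faithfully on $\cV$. So $\cU=\bigoplus_{i\le i_0}\cV^{\otimes i}$ is a generating sheaf for $i_0\gg0$. Thus every decorated twisted map has a type, and every family has a CM line bundle $\Lambda$.

Let $\cD^{\rm reg}\subset\cD$ be the open substack of everywhere regular objects, that is, of semistable lifts of $f$. Over it $\cW=Z$, so each such lift is a decorated twisted map with $\pi=\operatorname{id}$. These have finitely many types. Fix any finite set of types containing them, and let $\cT$ be the stack of decorated twisted maps whose type is in this set.

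\begin{Prop}\label{prop:T}
The morphism $\cT\to\cD$ is proper and of Deligne--Mumford type, and $\Lambda$ is relatively ample on its relative coarse space. Moreover, $\cD^{\rm reg}$ is an open and closed substack of $\cT\times_\cD\cD^{\rm reg}$.
\end{Prop}
\begin{proof}
By Proposition \ref{prop:twisted} and Lemma \ref{lem:CM}, the first sentence holds for twisted stable maps to $\cW$ over $\cD$. We check that condition (3) of Definition \ref{def:dtm} is open and closed.

Both $\cX$ and $Z_B$ are flat over $B$. So the open subset of $Z_B$ over which $\pi$ is an isomorphism commutes with base change. The condition that its complement has fibers of dimension less than $d$ is open.

Suppose now that $B$ is the spectrum of a DVR and that (3) holds generically. Let $\xi$ be a generic point of the closed fiber of $Z_B$. Over the DVR $\cO_{Z_B,\xi}$, the coarse space $X$ is proper, flat and generically isomorphic to the base. So it is isomorphic to the base. By Lemma \ref{lem:generic} and Proposition \ref{prop:W}, $\cW=Z_B$ near $\xi$. As $g$ is representable, $\cX=X$ over $\xi$. Thus (3) holds on the closed fiber.

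Finally, $\cD^{\rm reg}$ is the open locus of $\cT\times_\cD\cD^{\rm reg}$ where $\pi$ is an isomorphism. It is a section of a separated morphism, so it is also closed.
\end{proof}

\begin{Def}
Let $h\colon\cT\to D$ be the composition of $\cT\to\cD$ and $\cD\to D$. A decorated twisted map $x$ is \emph{semistable} if, for some open neighbourhood $U$ of $h(x)$, a positive power of $\Lambda$ has a section on $h^{-1}(U)$ which does not vanish at $x$. These form an open substack $\cT^{\rm ss}\subset\cT$.
\end{Def}

Let $D^\circ\subset D$ be the complement of the image of $\cD\smallsetminus\cD^{\rm reg}$. It is open, since $\cD\to D$ is a closed map. Let $\cD^\circ\subset\cD^{\rm reg}$ be its preimage. Every point of a fiber of $\cD\to D$ specializes to the unique closed point of that fiber. Hence $\cD^\circ$ parametrizes the semistable lifts whose polystable degeneration is again a lift. In particular, it contains all the polystable lifts.

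\begin{Teo}\label{thm:main}
The stack $\cT^{\rm ss}$ is of finite type and has a projective good moduli space, which maps to $D$ and to the coarse space of $S$. It contains $\cD^\circ$ as a saturated open substack.
\end{Teo}
\begin{proof}
Replace $\Lambda$ with a multiple which descends to a line bundle on the relative coarse space of $\cT\to\cD$. By Proposition \ref{prop:T}, the push-forward to $\cD$ of $\bigoplus_{k\ge0}\Lambda^{\otimes k}$ is a finitely generated algebra with coherent graded pieces. By the finite generation of invariants, the same holds for $\cB=\bigoplus_k h_*\Lambda^{\otimes k}$ on $D$.

Let $U\subset D$ be an affine open, and $\sigma\in\cB(U)$ homogeneous of positive degree. The relative coarse space of the locus $\{\sigma\ne0\}\subset h^{-1}(U)$ is affine over $\cD\times_DU$. So this locus is cohomologically affine, and its ring of functions is the degree zero part of $\cB(U)[1/\sigma]$. These loci cover $\cT^{\rm ss}$. Therefore $\cT^{\rm ss}\to\operatorname{Proj}_D\cB$ is a good moduli space. It is projective over $D$, which is projective by Theorem \ref{thm:sheaves}.

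By Proposition \ref{prop:T}, $\cD^\circ$ is open and closed in $h^{-1}(D^\circ)$. On $\cD^\circ$ the bundle $\cO(\ba)$ is canonically trivial, so
\[
\Lambda|_{\cD^\circ}\ \text{ is a multiple of }\ \langle K_{Z/S}+\cO_Z(c)\rangle^{d+1}.
\]
This is pulled back from $S$. A power of it comes from the coarse space of $S$, and hence from $D$. A local trivialization on $\cD^\circ$, extended by zero to the rest of $h^{-1}(D^\circ)$, shows that $\cD^\circ\subset\cT^{\rm ss}$. Being open and closed in the preimage of $D^\circ$, it is saturated.
\end{proof}

Theorem \ref{thm:intro} is the case $S=\cK_{d,v}(M)$. We next show that a limit of maps is modified only where its decorated sheaf is singular.

\begin{Prop}\label{prop:closure}
For a decorated twisted map in the closure of $\cD^{\rm reg}\subset\cT$, the morphism $\pi$ is an isomorphism over the regular locus of $(\cE,\tau)$.
\end{Prop}
\begin{proof}
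Realize it as the central fiber of a family over the local scheme $B$ of a smooth curve, with generic fiber in $\cD^{\rm reg}$. Restrict to the regular locus $U\subset Z_B$. There $\cW=U$, so $\cX=X$ and $K_X$ is $\pi$-ample. Write
\[
K_X+X_0=\pi^*(K_U+U_0)+E.
\]
The divisor $E$ is supported on the exceptional components of $X_0$. It is effective because $(U,U_0)$ is slc, and it is $\pi$-ample. By the negativity lemma on the normalizations, $E=0$. So $\pi$ is finite. It is an isomorphism on the generic fiber and $U_0$ is reduced, so it is an isomorphism.
\end{proof}

For the existence of limits no stability is needed.

\begin{Teo}\label{thm:extension}
Let $(C,0)$ be a pointed smooth curve, $Z^*\to C\smallsetminus\{0\}$ a projective locally stable family, and $\phi\colon Z^*\to\cM$ any morphism. After replacing $C$ with a finite cover of a neighbourhood of $0$, there is a family of twisted varieties $\cX\to C$ extending $Z^*$, and a representable morphism $\cX\to\cM$ extending $\phi$.
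\end{Teo}
\begin{proof}
A projective embedding makes $Z^*$ a family of stable maps to $M\times\bP^N$. By Theorem \ref{thm:DR}, after a base change it extends to a locally stable family $Z\to C$ with a map to $M$. Extend $\phi^*\cV$ to a graded coherent sheaf $\cE$ on $Z$.

Let $t$ be a local equation of $0$. On $Z^*$, the homomorphism $t^k\colon\cE\to\phi^*\cV$ induces a regular decoration. Increasing $k$ by one multiplies it by $t^e$ on $\cA_e(\cE)$, so for $k\gg0$ it extends to $Z$. The stack $\cW\to Z$ of Proposition \ref{prop:W} is an isomorphism over $Z^*$, and $\cW\to\cM$ restricts to $\phi$. The identity of $Z^*$ is a twisted stable map to $\cW$, and Proposition \ref{prop:twisted} provides its limit.
\end{proof}

\section{Two examples}\label{sec:examples}
In this section we identify the polystable maps in two cases, and deduce the corollaries stated in the introduction. We use the following observation. An open substack of $\cD^\circ$ whose $\bC$-points are all polystable is saturated, since it contains every point that specializes to one of them.

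\subsection{Principal bundles}\label{sub:bundles}
Let $\cM=\cB G_0$ with $G_0$ connected and reductive. Let $S=\spec\bC$, and let $Z$ be smooth. Choose a faithful representation $V$ of $G_0$ with trivial determinant, and let the $V_j$ be its irreducible summands. Take
\[
\theta_j(t)=\frac{P_j(t)}{n_j\deg Z}-\frac{t^d}{d!}.
\]
Recall that a $G_0$-bundle is \emph{slope stable} if the following holds. For every reduction to a proper parabolic subgroup, defined away from codimension two, and every non-trivial dominant character of this subgroup which is trivial on the center of $G_0$, the associated line bundle has negative degree. This is an open condition. We show that slope stable bundles are polystable in our sense.

By Lemma \ref{lem:generic} we need only consider saturated filtrations $F$ with $\rho(F)=0$, and these come from morphisms $\Theta_\eta\to\cB G_0$. Such a morphism consists of a cocharacter $\lambda$ of $G_0$ and a reduction of the generic fiber to the parabolic subgroup defined by $\lambda$ \cite[\S1.4]{HL}. The reduction extends away from codimension two. Let $\bar w_j$ be the mean weight of $\lambda$ on $V_j$. Our choice of $\theta_j$ gives
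\[
(d-1)!\,\delta(F)=\sum_j\sum_w(w-\bar w_j)\deg\operatorname{gr}^w\cE_j.
\]
Let $\lambda'$ be the rational cocharacter obtained by projecting $\lambda$ to the derived group. Its weights on $V_j$ are the numbers $w-\bar w_j$. So the right hand side is the degree attached to the rational character dual to $\lambda'$ under the trace form of $V$. This character is dominant and trivial on the center, and it is non-zero unless $\lambda$ is central.

Thus either $\wt_F<0$, or $\lambda$ is central. In the second case $\wt_F=0$, and $F$ comes from automorphisms of the bundle. By Theorem \ref{thm:sheaves} the bundle is polystable.

So the slope stable bundles form a saturated open substack of $\cT^{\rm ss}$. Its closure has a projective good moduli space. At a point of the closure $\cE$ is torsion free of degree zero, so the non-zero map $\det\tau\colon\det\cE\to\cO_Z$ is an isomorphism. The regular locus is then the locally free locus of $\cE$, whose complement has codimension at least two. Proposition \ref{prop:closure} completes the proof of Corollary \ref{cor:bundles}.

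Taking instead $S=\cK_{d,v}(\spec\bC)$, the same argument compactifies the moduli of pairs consisting of a canonically polarized manifold and a slope stable $G_0$-bundle on it.

\subsection{Fano fibrations}\label{sub:fano}
Let $\cM^{\rm s}\subset\cM$ be the properly stable locus. This is the open substack of points whose orbit in $Y$ is closed and has finite stabilizer. Suppose that $\phi\colon Z_s\to\cM$ sends every generic point $\eta$ to $\cM^{\rm s}$. If $\lambda(t)y$ has a limit for a point $y$ over $\phi(\eta)$, the limit lies in the same orbit and is fixed by $\lambda$. So $\lambda$ is trivial.

By Lemma \ref{lem:generic}, every non-trivial saturated compatible filtration has $\rho<0$. Hence $\phi$ is polystable for any $\cV$ and any $\theta_j$. These maps form an open substack of $\cD^\circ$, so they form a saturated open substack of $\cT^{\rm ss}$. This gives, in every dimension, a compactification of the class of maps studied for curves in \cite{DLI2}.

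Now let $\cM$ be the moduli stack of K-semistable Fano varieties of fixed dimension and volume. It is a quotient stack of finite type with a projective good moduli space $M$ \cite{LXZ,Xu}, and K-stable varieties are properly stable points \cite{BX}. If $K_Z$ is ample then every map $Z\to M$ is stable, and ampleness of $K_Z$ is an open condition on $\cK_{d,v}(M)$. We apply the previous paragraph with $S=\cK_{d,v}(M)$, and pull back the universal Fano variety along $\cX\to\cM$. This proves Corollary \ref{cor:fano}.

\end{document}
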